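\documentclass[paper=a4,fontsize=11pt,DIV=12,abstract=true]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\addtokomafont{disposition}{\rmfamily}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\ls}{\lesssim}
\newcommand{\dmin}{d_{\min}}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1:} \emph{#2}}
\DeclareMathOperator{\dv}{div}
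\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title{\LARGE Sedimentation of Inertial Particles above the Brinkman Scale: Convergence to the Density-Dependent Navier-Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ rigid spheres of radius $R$ that move under gravity in an incompressible Navier-Stokes or Stokes fluid in $\R^3$, coupled to it by Newton's laws and the no-slip condition. We assume $N^{-1}\ll R\ll N^{-1/3}(\log N)^{-2/3}$. Up to the logarithm, this is the whole range between the Brinkman scale and positive volume fraction. For initially well separated particles with compatible velocities, we prove that the suspension converges to a single fluid which obeys the density-dependent Navier-Stokes equations. When the total mass of the particles vanishes, we obtain the Boussinesq and the transport-Stokes system. The convergence is quantitative and holds as long as the limit solution is strong. On this time interval the microscopic solution remains regular and free of collisions.

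The proof rests on an estimate for the accelerations of the fluid and the particles which is uniform in $N$. We obtain it by differentiating the microscopic system along a Lipschitz flow that translates a neighbourhood of each particle. Together with a modulated energy argument, it controls the minimal distance between the particles.
\end{abstract}

\tableofcontents

\section{Introduction}

Dusty gases and sediment-laden currents are commonly computed as if the mixture were one incompressible fluid which is heavier wherever it contains particles. The microscopic description is very different. It consists of the Navier-Stokes equations in a moving perforated domain and of Newton's laws for every particle. The purpose of this article is to pass rigorously from the second description to the first.

The particles are balls $B_i=\overline{B_R(X_i)}$, $1\le i\le N$, with velocities $V_i$ and angular velocities $\Omega_i$. The radius $R$ depends on $N$. In dimensionless form, the velocity field satisfies
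\begin{equation}\label{fluid}
\left\{\begin{aligned}
\kappa(\partial_tu_N+u_N\cdot\nabla u_N)-\Delta u_N+\nabla p_N=0,\quad \dv u_N&=0&&\text{in }\R^3\setminus\textstyle\bigcup_iB_i,\\
u_N&=V_i+\Omega_i\times(x-X_i)&&\text{in }B_i,
\end{aligned}\right.
\end{equation}
and vanishes at infinity. The particles move according to $\dot X_i=V_i$ and
\begin{equation}\label{newton}
\begin{aligned}
\Big(\kappa|B_R|+\frac{\mu_N}N\Big)\dot V_i&=\frac gN+\int_{\partial B_i}\sigma[u_N]n\dd S,\\
\frac{2R^2}5\Big(\kappa|B_R|+\frac{\mu_N}N\Big)\dot\Omega_i&=\int_{\partial B_i}(x-X_i)\times\sigma[u_N]n\dd S .
\end{aligned}
\end{equation}
Here $\sigma[u_N]=2eu_N-p_N\Id$, $e$ is the symmetric gradient, and $n$ points into the fluid. The constant $\kappa\ge0$ is the density of the fluid, $\mu_N/N\ge0$ is the mass of a particle in excess of the displaced fluid, and $g/N$ is its weight corrected for buoyancy. For $\kappa=0$ this is the model of H\"ofer and Schubert \cite{HS23a}, whose parameter $\lambda_N$ is $1/\mu_N$.

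Two further parameters are the interaction strength and the volume fraction,
\[
\gamma_N=NR,\qquad \phi_N=NR^3 .
\]
A particle moves relative to the fluid around it at a speed of order $1/\gamma_N$. At the Brinkman scale $\gamma_N\sim1$ the two phases therefore keep different velocities. For $\phi_N\sim1$ the particles change the viscosity. We treat the range in between. Roughly speaking, we show that for $\gamma_N\to\infty$, $\phi_N\to0$ and $\mu_N\to\mu_*$ the limit of \eqref{fluid}--\eqref{newton} is
\begin{equation}\label{limit}
\left\{\begin{aligned}
\partial_t\rho_*+u_*\cdot\nabla\rho_*&=0,&\rho_*(0)&=\rho^0,\\
(\kappa+\mu_*\rho_*)(\partial_tu_*+u_*\cdot\nabla u_*)-\Delta u_*+\nabla p_*&=\rho_*g,&\dv u_*&=0 .
\end{aligned}\right.
\end{equation}
For $\mu_*>0$ these are the density-dependent Navier-Stokes equations, with vacuum outside the cloud if $\kappa=0$. For $\mu_*=0$ they reduce to the Boussinesq system if $\kappa>0$, and to the transport-Stokes system if $\kappa=0$. The two cases with $\kappa=0$ are the regimes left open in \cite[Remark 1.3(i)]{HS23a}. To our knowledge, neither the density-dependent Navier-Stokes equations nor the Boussinesq system have been obtained before as the limit of a dilute suspension of rigid particles.

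\subsection{Previous results}

\subsubsection*{Homogenization results}

If the motion of the particles is prescribed, they generate a Brinkman force for $\gamma_N\sim1$ \cite{All90,DGR08}, and fixed obstacles lead to Darcy's law for $\gamma_N\to\infty$ \cite{All90}. For freely moving bodies in a Navier-Stokes fluid, much less is known. A Brinkman term is derived in \cite{BFRZ24} for balls that are so heavy that they do not move in the limit. In \cite{FRZ22,BFRZ26} it is shown that sufficiently few bodies have no effect at all. These results apply to weak solutions and allow for collisions. In three dimensions they require $N\ll R^{-3/5}$, so that $\gamma_N\to0$.

\subsubsection*{Mean-field results}

For inertialess particles in a Stokes fluid, the dilute regime was identified in \cite{JO04}, and the transport-Stokes system was derived in \cite{Hof18a,Mec19,HS21}. The result of \cite{Hof18a} includes $\gamma_N\to\infty$ for particles at mutual distance at least of order $N^{-1/3}$.

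For particles with inertia, the available results concern $\kappa=0$ and $\gamma_N\sim1$. The limit $\mu_N\to0$ is treated in \cite{HS23a,HS23b}. For $\mu_N\sim1$, H\"ofer, Mecherbet and Schubert \cite{HMS25} derived the monokinetic Vlasov-Stokes equations on a short time interval, which may be smaller than the life span of the limit solution. These three papers are the closest to ours. They estimate the drag force on a particle by $\gamma_N/N$ times a bound on the velocities, which loses a factor $\gamma_N$ in our regime.

\subsubsection*{Results on the limit system}

Systems of the form \eqref{limit} are known to be high friction limits of kinetic models. We refer to \cite{GJV04,HM24} for the density-dependent Navier-Stokes equations, to \cite{Ert22} for the Boussinesq system and to \cite{Hof18b} for the transport-Stokes system. In these works the drag law is part of the model, and no individual particles are present. For the theory of strong solutions with variable density we refer to \cite{LS78,CK03,DM19}.

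\subsection{Statement of the main results}

We fix $\kappa\ge0$ and $g\in\R^3$ with $|g|\le1$. We write $\|\cdot\|_q$ for the norm of $L^q(\R^3)$, $\dot H^1=\{v\in L^6:\nabla v\in L^2\}$, and $\W_q$ for the $q$-Wasserstein distance. We set
\[
\rho_N=\frac1N\sum_i\delta_{X_i},\qquad \dmin=\min_{i\ne j}|X_i-X_j| .
\]
Let $\rho^0$ be a bounded probability density with compact support. We call a solution of \eqref{limit} \emph{strong} on $[0,T]$ if
\begin{equation}\label{strong}
u_*\in H^1(0,T;\dot H^1),\quad \nabla u_*\in L^\infty(0,T;H^1)\cap L^2(0,T;L^\infty),\quad \kappa u_*\in H^1(0,T;L^2).
\end{equation}
We measure the distance between the two systems by
\[
\cH_N=\W_3(\rho_N,\rho_*)^2+\kappa\|u_N-u_*\|_2^2+\frac{\mu_N}N\sum_i|V_i-u_*(X_i)|^2 .
\]

A vector field is called \emph{rigid} if it coincides with a rigid motion in each $B_i$. Let $f\in L^2$ and $G,H\in(\R^3)^N$. A rigid divergence free field $u\in\dot H^1$ is the \emph{steady flow with data} $(f,G,H)$ if there is $p\in L^6$ such that
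\begin{equation}\label{steady}
\int\nabla u:\nabla\varphi-p\dv\varphi=\int f\cdot\varphi+\frac1N\sum_i\Big(G_i\cdot\varphi(X_i)+\frac R2H_i\cdot\curl\varphi(X_i)\Big)
\end{equation}
for all rigid $\varphi\in H^1$ with compact support. Thus $f$ is a body force, and particle $i$ is subject to the additional force $G_i/N$ and torque $RH_i/N$.

We assume that there is $M\ge1$ such that the following holds.
\begin{enumerate}[label=(H\arabic*),leftmargin=3em]
\item\label{H1} $\gamma_N\to\infty$, $\phi_N(\log N)^2\to0$, $\mu_N\to\mu_*\in[0,\infty)$ and $\kappa+\mu_N>0$.
\item\label{H2} $\dmin(0)\ge M^{-1}N^{-1/3}$ and $|X_i(0)|\le M$ for all $i$.
\item\label{H3} $\|\nabla u_N(0)\|_2\le M$, $\kappa u_N(0)\in L^2$, and $u_N(0)$ is the steady flow with data $f=f^0_N$, $G_i=g+h_N(X_i(0))$, $H=0$, where
\[
\|f_N^0\|_{L^2\cap L^6}\le M\kappa,\qquad \|h_N\|_{H^1\cap W^{1,\infty}}\le M\frac{\mu_N}{\kappa+\mu_N}.
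\]
\item\label{H4} $\cH_N(0)\to0$.
\end{enumerate}
For each large $N$ there is a unique maximal strong solution of \eqref{fluid}--\eqref{newton}, see Appendix \ref{sec:fixedN}.

\begin{thm}\label{main}
Let $(\rho_*,u_*)$ be a strong solution of \eqref{limit} on $[0,T]$, and assume \ref{H1}--\ref{H4}. There is $C$, depending only on $M,T,\kappa,\mu_*$ and $(\rho_*,u_*)$, with the following property. For all sufficiently large $N$, the strong solution of \eqref{fluid}--\eqref{newton} exists on $[0,T]$ and satisfies
\begin{gather}
\sup_{[0,T]}\cH_N+\int_0^T\|\nabla(u_N-u_*)\|_2^2\dd t\le C\Big(\cH_N(0)+\frac1{\gamma_N}+\phi_N+|\mu_N-\mu_*|^2\Big),\label{rate}\\
\inf_{[0,T]}\dmin\ge C^{-1}N^{-1/3}.\label{dmin}
\end{gather}
Moreover, $u_N\to u_*$ in $L^2(0,T;L^\infty(\R^3))$.
\end{thm}

Remark \ref{rem:thm} concerns the conclusions, and Remark \ref{rem:ass} the assumptions.

\begin{rem}\label{rem:thm}
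\begin{enumerate}[(i)]
\item No smallness of $T$, of the data or of $\mu_*$ is required, and $\mu_N$ need not be related to $\gamma_N$ or $\phi_N$. For $\kappa>0$, the ratio of particle density to fluid density may be anything between $1$ and $C/\phi_N$.
\item The last assertion implies that every particle follows the limit flow: $X_i$ stays within distance $o(1)$ of the trajectory of $u_*$ issued from $X_i(0)$, uniformly in $i$ and $t$.
\item The terms $1/\gamma_N$ and $\phi_N$ in \eqref{rate} are the energies of the Stokeslets and of the dipoles around the particles, which $u_*$ does not resolve. For instance, rigidity gives $\|\nabla(u_N-u_*)\|_2^2\ge\int_{\bigcup B_i}|eu_*|^2$.
\item We also show that $V_i$ differs from the local mean of $u_N$ by $O(1/\gamma_N)$ in an averaged sense, see \eqref{z6}. This is the cancellation whose absence is identified as the obstacle in \cite[Remark 1.3(i)]{HS23a}.
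\end{enumerate}
\end{rem}

\begin{rem}\label{rem:ass}
\begin{enumerate}[(i)]
\item For $\kappa=\mu_*=0$ the solution of \eqref{limit} is global \cite{HS21}, and \eqref{strong} follows from the representation of $u_*$ by the Oseen tensor. Hence $T$ is arbitrary. In the other cases \eqref{strong} is the usual regularity of local solutions with compatible data, cf.\ \cite{CK03}. We take the solution as given.
\item The separation in \ref{H2} is the one used in \cite{Hof18a,HS21}. It excludes independent random positions, which we do not treat.
\item Assumption \ref{H3} is a microscopic version of the compatibility condition in \cite{CK03}. It bounds the initial forces, and it excludes general ill-prepared velocities. If $\kappa=0$ or $\mu_*>0$, it holds for a suspension \emph{released from rest}: take $f_N^0=0$ and $h_N=-g$ on $B_M(0)$. For example, in the model of \cite{HS23a} with $\lambda_N\to\infty$ and $\gamma_N\to\infty$, such data satisfy for every $T$
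\[
\sup_{[0,T]}\W_3(\rho_N,\rho_*)\le C\big(\W_3(\rho_N(0),\rho^0)+\lambda_N^{-1/2}+\gamma_N^{-1/2}+\phi_N^{1/2}\big),
\]
where $\rho_*$ solves the transport-Stokes system.
\item If $\kappa>0$, $u_*(0)\in C_c^\infty$ and $\W_3(\rho_N(0),\rho^0)\to0$, one may take $h_N=0$ and $f_N^0=-\Delta u_*(0)-\rho^0g$, for any $\mu_*\ge0$. Then $u_N(0)\to u_*(0)$ in $\dot H^1$ by Proposition \ref{pro:steady}(iv) and \eqref{loeper}. The convergence also holds in $L^2$, because the forces have bounded support and zero sum.
\end{enumerate}
\end{rem}

\subsection{Elements of the proof and outline of the paper}

\emph{Modulated energy argument.} As long as the particles are well separated, $u_N$ solves the momentum equation in \eqref{limit} up to a small error in $\dot H^{-1}$, and an energy estimate gives \eqref{rate}. The difficulty is to keep the particles separated. This requires a Lipschitz bound on their velocities, and hence a bound on the drag forces in $\ell^q$ for some $q>3$.

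\emph{Estimates for the accelerations.} By Newton's law, the rescaled drag force is $g-\mu_N\dot V_i$. We therefore estimate accelerations, by differentiating the microscopic system in time. For fluids with discontinuous density, such estimates go back to Hoff \cite{Hoff95}; see also \cite{DM19}, and \cite{LSZ18} for the integration by parts in time that we use for the pressure. The fluid's own material derivative is not suitable here, since $\nabla u_N$ can be as large as $1/(NR^2)$ near the particles.

\emph{The carrier field.} We differentiate instead along a Lipschitz field $b$ that equals $V_i$ on a ball of radius $d\sim N^{-1/3}$ around $X_i$. The particles may slip relative to the fluid at speeds much larger than $d$, so a cut-off does not suffice to construct $b$. We fill space with fictitious particles that obey Stokes' drag law in the averaged flow. The true particles follow them up to velocity errors $o(d)$, which can be corrected by a cut-off. Our form of the drag law is adapted from \cite[Lemma 5.1]{HS23a}. The idea of integrating it in time to bound velocity differences appears in \cite{HS23a,HMS25}.

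\emph{Propagation of the minimal distance.} The estimates for the accelerations are superlinear, and their constants depend on $\dmin$. We close them up to time $T$ by a buckling argument in the spirit of \cite{Hau09,HS23a}. Interpolation with \eqref{rate} bounds the Lipschitz constant of $b$ by a universal multiple of that of $u_*$, up to an error that vanishes as $N\to\infty$.

Section \ref{sec:steady} treats the steady problem. Section \ref{sec:proof} contains the construction of $b$, the modulated energy argument and the proof of Theorem \ref{main}. The uniform estimates used there are proved in Sections \ref{sec:slip} and \ref{sec:acc}.

\section{Estimates for the steady problem}\label{sec:steady}

We fix $c_0\in(0,1)$ and set $d=c_0N^{-1/3}$. In this section we assume \ref{H1}, that $N$ is large, and that $\dmin\ge8d$. We drop the index $N$ from $\gamma,\phi,\mu$. Constants in $\ls$ and $\sim$ may depend on $c_0$, whereas \emph{universal} constants do not. We have
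\begin{equation}\label{scales}
\gamma d^2\sim R/d\sim\phi^{1/3},\qquad d\ls\gamma^{-1/2},\qquad \phi\log N\le\phi^{1/2}.
\end{equation}
For $A=(A_i)_{i\le N}$ we use the \emph{normalized} norms $|A|_q=(\frac1N\sum_i|A_i|^q)^{1/q}$. They increase with $q$, and
\begin{equation}\label{inverse}
|A|_6\ls d^{-1}|A|_2,\qquad |A|_\infty\ls d^{-3/2}|A|_2 .
\end{equation}

Let $Q_i=B_d(X_i)$ and $\cO=\R^3\setminus\bigcup_iQ_i$. Let $\chi\in C_c^\infty(B_{2d})$ be the rescaling of a fixed radial cut-off, with $\chi=1$ on $B_d$, and let $\chi_i=\chi(\cdot-X_i)$. The Sobolev-Poincar\'e inequality in $Q_i$ and the trace inequality in $B_i$ give
\begin{equation}\label{cell}
\fint_{Q_i}\Big|\varphi-\fint_{\partial B_i}\varphi\Big|^2+R^2\fint_{B_i}|\nabla\varphi|^2\ls\frac1R\int_{Q_i}|\nabla\varphi|^2 .
\end{equation}
We denote the Oseen tensor by $\Phi$, its pressure by $\Pi(x)=x/(4\pi|x|^3)$, and normalized surface measure by $\delta_{\partial B}$. We set $If=|\cdot|^{-2}*|f|$, so that
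\begin{equation}\label{riesz}
\|If\|_6\ls\|f\|_2,\qquad \|If\|_\infty\ls\|f\|_2+\|f\|_6 .
\end{equation}

The first lemma is \cite[Lemma 5.1]{HS23a} in the presence of a body force.

\begin{lem}\label{lem:stokes}
There are matrix fields $\omega$ and $\Psi$, supported in $B_d$, with $\int\omega=\Id$, $|\nabla^l\omega|\le C_ld^{-3-l}$ and $|\Psi(y)|\le C/|y|$ for universal constants, such that the following holds. If $u$ is the steady flow with data $(f,G,H)$, then
\begin{equation}\label{stokeslaw}
u(X_i)=U(X_i)+\frac{G_i}{6\pi\gamma}+r_i,\qquad\text{where}\quad U=\omega*u,\quad r_i=(\Psi*f)(X_i).
\end{equation}
Moreover, whenever $|f|\le|f_1|+|f_2|$,
\begin{equation}\label{r}
|r|_2\ls d^2\|f\|_2,\quad |r|_6\ls d^2\|f_1\|_6+d\|f_2\|_2,\quad |r|_\infty\ls d^{3/2}\|f_1\|_6+d\|If_2\|_\infty .
\end{equation}
\end{lem}

\begin{proof}
Let $k(y)=1$ for $|y|\le R$ and $k(y)=\frac{3R}{2|y|}-\frac{R^3}{2|y|^3}$ otherwise. For $W\in\R^3$, the Stokes flow of a ball translating with velocity $W$ is $\frac12\curl(k\,W\times y)=6\pi R\,\Phi*(W\delta_{\partial B_R})$. Set
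\[
\Psi(y)W=\frac1{12\pi R}\curl\big(\chi(2y)k(y)\,W\times y\big).
\]
Cutting off the pressure in the same way, we obtain a compactly supported $\pi$ with $-\Delta\Psi W+\nabla\pi=W\delta_{\partial B_R}-\omega W$. This defines $\omega$, and integration gives $\int\omega=\Id$. By isotropy, $\omega$ and $\Psi$ are even and symmetric. The pointwise bounds follow from the formula. Testing \eqref{steady} with $\Psi(\cdot-X_i)W$ gives \eqref{stokeslaw}, and \eqref{r} follows from H\"older's inequality in each $Q_i$ and \eqref{inverse}.
\end{proof}

With $y=x-X_j$, the flow generated by particle $j$ in isolation is
\[
s_j=\frac1N\Phi*(G_j\delta_{\partial B_j})+\frac{R\,H_j\times y}{8\pi N\max(R,|y|)^3}.
\]
We split $u$ into a singular and a regular part, and introduce two norms of the data:
\begin{gather*}
u^s=\sum_j\chi_js_j,\qquad u^r=u-u^s,\\
F=\|f\|_2+|G|_2+|H|_2,\qquad Z=\|If\|_\infty+|G|_6+Rd^{-3/2}|H|_2 .
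\end{gather*}

\begin{prop}\label{pro:steady}
Let $u$ be the steady flow with data $(f,G,H)$ and angular velocities $\Omega_i$.
\begin{enumerate}[(i)]
\item We have $|\Omega_i-H_i/(8\pi NR^2)|\ls R^{-1/2}F$ and
\[
\|\nabla u^r\|_6+\|\nabla U\|_6+\big\||\nabla u|+|p|\big\|_{L^6(\cO)}+\gamma^{1/2}\|\nabla u^s\|_2+d^{-1/2}\|u^r-U\|_\infty\ls F .
\]
\item $\|u^s\|_\infty+\|I\nabla u^s\|_\infty\ls\max_i\|u^s\|_{L^\infty(B_i)}+d^{1/2}F$.
\item $\|\nabla u\|_{L^\infty(\cO)}+\|\nabla U\|_\infty\ls Z$. If $f=f_1+f_2$ in $L^2$, then
\[
|\nabla U(x)-\nabla U(x')|\ls|x-x'|^{1/2}(\|f_1\|_6+|G|_6)+\|If_2\|_\infty+Rd^{-3/2}|H|_2+\phi^{1/2}Z .
\]
\item For all divergence free $\varphi\in C_c^\infty(\R^3)$, rigid or not,
\[
\Big|\int(\nabla u:\nabla\varphi-f\cdot\varphi)-\frac1N\sum_iG_i\cdot\fint_{Q_i}\varphi\Big|\ls(\gamma^{-1/2}F+\phi^{1/2}Z)\|\nabla\varphi\|_2 .
\]
\item If $\xi=\sum_i\chi_iY_i$ with $Y\in(\R^3)^N$, and $\nu=1+d^{-1}\phi^{5/6}\log N$, then
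\[
\|\xi\cdot\nabla u\|_{6/5}\ls|Y|_2F,\qquad \Big|\int p\tr(\nabla u\nabla\xi)\Big|\ls\nu|Y|_2FZ .
\]
\end{enumerate}
\end{prop}

The proof uses the contraction property behind the method of reflections, cf.\ \cite{Hof18a,Hof21}.

\begin{proof}
Set $A_j=|G_j|+|H_j|$ and $S_kY(x)=\frac1N\sum_j|Y_j|(d+|x-X_j|)^{-k}$. This function is bounded by a multiple of $(d+|\cdot|)^{-k}*\sum_j|Y_j|\1_{Q_j}$. We split the kernel at distance $1$ and use Young's inequality and \eqref{riesz}. This gives, for $q\in\{6,\infty\}$,
\begin{equation}\label{sums}
\begin{gathered}
\|S_2Y\|_6\ls|Y|_2,\qquad \|S_2Y\|_\infty\ls\min\{|Y|_6,\,d^{-1/2}|Y|_2\},\\
\|S_3Y\|_q\ls|Y|_q\log N,\qquad \|S_3Y\|_\infty\ls d^{-3/2}|Y|_2 .
\end{gathered}
\end{equation}
Since $S_kY$ varies by a bounded factor on each $Q_j$, the same bounds hold for the norms $|\cdot|_q$ of its values at the points $X_j$.

\step1{Decomposition.}
By \eqref{steady}, the distribution $-\Delta u+\nabla p-f$ is a sum of distributions $T_j\in H^{-1}$ supported in $B_j$. Define $\psi_j=\Phi*T_j-s_j$, with pressure $\pi_j$. Then
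\[
u=u_f+\sum_j(s_j+\psi_j),
\]
where $u_f$ solves the Stokes equations in $\R^3$ with source $f$. By Liouville's theorem, $\nabla u_f=\nabla\Phi*f$, and its pressure is $\Pi*f$. The source of $s_j$ is the functional
\begin{equation}\label{source}
\varphi\mapsto\frac1N\Big(G_j\cdot\fint_{\partial B_j}\varphi+\frac R2H_j\cdot\fint_{B_j}\curl\varphi\Big).
\end{equation}
Hence the source of $\psi_j$ annihilates all test functions that are rigid in $B_j$. By Korn's inequality, a divergence free $\varphi$ agrees in $B_j$, up to a rigid motion, with a divergence free field of $\dot H^1$ norm $\ls\|e\varphi\|_{L^2(B_j)}$. Therefore
\begin{equation}\label{dual}
\Big|\int\nabla\psi_j:\nabla\varphi\Big|\ls\|\nabla\psi_j\|_2\|e\varphi\|_{L^2(B_j)} .
\end{equation}

\step2{Estimate of the dipoles $\psi_j$.}
Let $\alpha_j=(\fint_{B_j}|\nabla(u-s_j-\psi_j)|^6)^{1/6}$, which is finite. Since $u$ and $s_j$ are rigid in $B_j$, we have $\|e\psi_j\|_{L^6(B_j)}\ls R^{1/2}\alpha_j$. We claim that
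\begin{equation}\label{dipole}
\begin{gathered}
\|\nabla\psi_j\|_2\ls R^{3/2}\alpha_j,\qquad\|\nabla\psi_j\|_6\ls R^{1/2}\alpha_j,\\
|\nabla\psi_j|+|\pi_j|\ls R^3\alpha_j|x-X_j|^{-3}\quad\text{for }|x-X_j|\ge2R .
\end{gathered}
\end{equation}
By scaling we may take $R=1$. The first bound is \eqref{dual} with $\varphi=\psi_j$. The third follows by Taylor expansion of $\Phi$ and $\Pi$, because the source has zero mean. For the second, Korn's inequality bounds $\psi_j$ in $W^{1,6}(B_j)$, and the $W^{1,6}$ estimate for the Stokes Dirichlet problem in an annulus \cite[Theorem IV.6.1]{Gal11} does the rest.

By the decomposition and \eqref{dipole},
\[
\alpha_j\ls\Big(\fint_{B_j}(If)^6\Big)^{1/6}+(S_2G+RS_3H+\phi S_3\alpha)(X_j).
\]
As $\phi\log N$ is small, \eqref{sums} allows us to absorb the last term, both in $|\cdot|_6$ and in $|\cdot|_\infty$. Using also $RS_3\le S_2$ and $|\alpha|_\infty\le N^{1/6}|\alpha|_6$, we get
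\begin{equation}\label{alpha}
|\alpha|_6\ls\phi^{-1/6}F,\quad \|\phi S_3\alpha\|_6\ls\phi^{5/6}F\log N\ls F,\quad |\alpha|_\infty\ls\min\{R^{-1/2}F,Z\}.
\end{equation}

\step3{Proof of (i) and (ii).}
In $B_j$ the gradient of $u-s_j$ is constant and $\ls\alpha_j$. This gives the bound on $\Omega_j$. Next,
\begin{equation}\label{pointwise}
\begin{aligned}
|\nabla u^r|&\ls If+S_2A+\phi S_3\alpha+\textstyle\sum_j\1_{Q_j}|\nabla\psi_j|&&\text{in }\R^3,\\
|\nabla u|+|p|&\ls If+S_2G+RS_3H+\phi S_3\alpha&&\text{in }\cO .
\end{aligned}
\end{equation}
Both right-hand sides are $\ls F$ in $L^6$, by \eqref{sums}, \eqref{dipole} and \eqref{alpha}. For the singular part we have
\begin{equation}\label{near}
|s_j|\ls\frac{A_j}{N(R+|y|)},\qquad|\nabla(\chi_js_j)|\ls\frac{A_j\1_{|y|\le2d}}{N(R+|y|)^2},\qquad\|s_j\|_{L^\infty(B_j)}\sim\frac{A_j}\gamma .
\end{equation}
Hence $\|\nabla u^s\|_2\ls\gamma^{-1/2}|A|_2$, $\|\omega*\nabla u^s\|_6\ls d|A|_6$ and $\|\omega*u^s\|_\infty\ls d^2|A|_\infty$. With \eqref{inverse} and Morrey's inequality for $u^r$, this proves (i). Moreover, \eqref{near} gives $|u^s|+I\nabla u^s\ls|A|_\infty/\gamma+dS_2A$, which proves (ii).

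\step4{Proof of (iii).}
The bound in $\cO$ follows from \eqref{pointwise}. We examine the contributions to $\nabla U=\omega*\nabla u$.

The contribution of $f_k$ is $\ls\|If_k\|_\infty$. That of the forces $G_j$ is $\ls S_2G\ls|G|_6$. By the Calder\'on-Zygmund inequality, the contributions of $f_1$ and $G$ have gradients bounded in $L^6$ by $\|f_1\|_6$ and $|G|_6$, respectively. Morrey's inequality gives their H\"older continuity.

The torques contribute $\ls RS_3H\ls Rd^{-3/2}|H|_2$; near $X_j$, put the derivative on $\omega$. Finally, $|\omega*\nabla\psi_j|\ls d^{-3/2}\|\nabla\psi_j\|_2\ls\phi^{1/2}\alpha_j$. We use this in $B_{2d}(X_j)$ and the decay in \eqref{dipole} elsewhere. So the dipoles contribute $\ls(\phi^{1/2}+\phi\log N)|\alpha|_\infty\ls\phi^{1/2}Z$.

\step5{Proof of (iv) and (v).}
By \eqref{cell}, the sum of the functionals \eqref{source} equals $\frac1N\sum_jG_j\cdot\fint_{Q_j}\varphi$ up to an error $\ls\gamma^{-1/2}F\|\nabla\varphi\|_2$. By \eqref{dual}, the dipoles contribute $\ls\phi^{1/2}|\alpha|_2\|\nabla\varphi\|_2$. This proves (iv).

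By \eqref{near} and H\"older's inequality,
\[
\|\xi\cdot\nabla u\|_{6/5}\ls\|\xi\|_{3/2}\|\nabla u^r\|_6+d|Y|_2|A|_3\ls|Y|_2F .
\]
For the pressure term, set $\bar p=\Pi*\big(f+\frac1{N|B_d|}\sum_jG_j\1_{Q_j}\big)$, so that $\|\nabla\bar p\|_2\ls F$. Torques generate no pressure and $\Pi$ is harmonic away from $0$. By the mean value property, $p=\bar p+\sum_j\pi_j$ in $\cO$, which contains the support of $\nabla\xi$. Since $\dv u=0$, the integral of $\tr(\nabla u\nabla\xi)$ over each $B_{2d}(X_i)$ vanishes. We may thus subtract from $\bar p$ its mean on each of these balls. Their total volume is $\ls1$, so Poincar\'e's inequality gives
\[
\Big|\int p\tr(\nabla u\nabla\xi)\Big|\ls\big(d\|\nabla\bar p\|_2+\|\phi S_3\alpha\|_6\big)\|\nabla u\|_{L^\infty(\cO)}\|\nabla\xi\|_2 .
\]
We conclude by \eqref{alpha}, (iii) and $\|\nabla\xi\|_2\ls d^{-1}|Y|_2$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

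\subsection{Notation and the carrier field}

From now on we assume \ref{H1}--\ref{H4}, take $c_0\le1/(16M)$, and write $u,p,h,f^0$ for $u_N,p_N,h_N,f_N^0$. Implicit constants may also depend on $M,T,\kappa,\mu_*$ and $(\rho_*,u_*)$. Terms with a vanishing prefactor are understood to be absent.

We multiply \eqref{fluid} by a rigid test function, integrate by parts and use \eqref{newton}. This shows that $u(t)$ is the steady flow with data
\begin{equation}\label{data}
f=-\kappa(\partial_tu+u\cdot\nabla u),\qquad G_i=g-\mu\dot V_i,\qquad H_i=-\tfrac25\mu R\dot\Omega_i .
\end{equation}
Here $f$ is defined in all of $\R^3$. Its restriction to $B_i$ accounts for the mass $\kappa|B_R|$, since the centripetal acceleration is orthogonal to rigid motions of the ball. As long as $\dmin\ge8d$, the objects $U,r,u^r,u^s,F,Z$ refer to the data \eqref{data}. We set
\[
\theta=\kappa+\mu,\qquad\tau=\frac\mu{6\pi\gamma},\qquad g_\gamma=\frac g{6\pi\gamma},\qquad z_i=V_i-U(X_i)-g_\gamma .
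\]
Thus $\tau$ is the relaxation time of a particle, and $z_i$ is its slip velocity in excess of the settling speed. Note that $\tau/\theta\le1/\gamma$. The drag law \eqref{stokeslaw} reads
\begin{equation}\label{drag}
z_i=r_i-\tau\dot V_i,\qquad G_i=g+6\pi\gamma(z_i-r_i).
\end{equation}

The operator $\cP\varphi=\varphi+\sum_i\chi_i(\varphi(X_i)-\varphi)$ makes a field constant on each $Q_i$. We put
\[
\tau'=0\quad\text{if }\kappa>0\text{ and }\tau\le d^{5/3},\qquad\tau'=\tau\quad\text{otherwise}.
\]
The \emph{carrier field} $b$ and the velocity $v$ of the fictitious particles are defined by
\begin{equation}\label{carrier}
b=v+\sum_i\chi_i\zeta_i,\qquad\zeta_i=V_i-v(X_i),\qquad\tau'(\partial_tv+b\cdot\nabla v)+v=\cP U+g_\gamma .
\end{equation}
If $\tau'=0$, this is an explicit formula. If $\tau'>0$, we prescribe
\[
v(0)=\cP\Big(U(0)+\frac h{6\pi\gamma}\Big)+g_\gamma
\]
and solve \eqref{carrier} as follows. First solve $\tau\dot v_i+v_i=U(X_i)+g_\gamma$ with $v_i(0)=v(0,X_i(0))$, and set $\zeta_i=V_i-v_i$. Then solve the characteristic system
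\[
\partial_t\Theta=W+\sum_i\chi_i(\Theta)\zeta_i,\qquad\tau\partial_tW+W=(\cP U)(\Theta)+g_\gamma,\qquad(\Theta,W)|_{t=0}=(\mathrm{id},v(0)).
\]
Its coefficients are Lipschitz in space. Hence $\Theta_t$ is bi-Lipschitz for short times, and we set $v=W\circ\Theta_t^{-1}$. The construction continues as long as $\nabla b$ stays bounded. By uniqueness, the characteristics starting in $Q_i$ are translates of $X_i$ with $W=v_i$. So in both cases
\[
b=V_i\quad\text{in }Q_i,
\]
and $\nabla b$ is supported in $\cO$. In general $b$ is not divergence free.

For a function of $(t,x)$ we write $\dot\varphi=\partial_t\varphi+b\cdot\nabla\varphi$. In particular, $\dot u=\dot V_i+\dot\Omega_i\times(x-X_i)$ in $B_i$, so that $\dot u$ is rigid. We set
\[
w=u-b,\qquad L=\|\nabla b\|_\infty,\qquad m=\kappa+\frac\mu{N|B_R|}\sum_i\1_{B_i},\qquad E=\int m|\dot u|^2 .
\]
Since $f=-\kappa(\dot u+w\cdot\nabla u)$, \eqref{data} gives
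\begin{equation}\label{F}
F\ls1+(\theta E)^{1/2}+\|w\|_\infty\|\nabla u\|_2 .
\end{equation}
Finally, $\tilde\rho=\frac1{N|B_d|}\sum_i\1_{Q_i}$ is a probability density with $\|\tilde\rho\|_\infty\ls1$. It is pushed forward by the flow of $b$.

\subsection{Modulated energy argument}

We use Loeper's inequality \cite{Loe06}, see \cite{HS21} for general exponents. For bounded probability densities and $1<q<\infty$,
\begin{equation}\label{loeper}
\Big|\int(\rho_1-\rho_2)\varphi\Big|\le\max\{\|\rho_1\|_\infty,\|\rho_2\|_\infty\}^{1/q'}\,\W_q(\rho_1,\rho_2)\|\nabla\varphi\|_{q'} .
\end{equation}

\begin{prop}\label{pro:energy}
Assume that $u$ and $b$ exist on $[0,T_N]\subset[0,T]$, with $\dmin\ge8d$. Then
\begin{multline*}
\sup_{[0,T_N]}\cH_N+\int_0^{T_N}\|\nabla(u-u_*)\|_2^2\ls\cH_N(0)+|\mu-\mu_*|^2+\frac1\gamma\sup_{[0,T_N]}(1+\|\nabla u\|_2^2)\\
+\int_0^{T_N}\Big(\frac{F^2+\mu^2\|\nabla\dot u\|_2^2}\gamma+\phi Z^2+\|w\|^2_{L^6(\tilde\rho)}\Big).
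\end{multline*}
\end{prop}

\begin{proof}
Let $\bar u=u-u_*$ and $a_*=\partial_tu_*+u_*\cdot\nabla u_*\in L^2(0,T;\dot H^1)$. Take an optimal plan for $\W_3(\tilde\rho(0),\rho^0)$ and transport it by the flows of $b$ and $u_*$. Let $\eta(t)^3$ be the cost of the resulting plan. Then $\W_3(\tilde\rho,\rho_*)\le\eta$ and
\begin{equation}\label{eta}
\ddt\eta\le\|\nabla u_*\|_\infty\eta+\|b-u_*\|_{L^3(\tilde\rho)}\ls\|\nabla u_*\|_\infty\eta+\|\nabla\bar u\|_2+\|w\|_{L^6(\tilde\rho)} .
\end{equation}
The modulated energy is $\tilde\cH=\eta^2+\int(\kappa+\mu\tilde\rho)|\bar u|^2$. We have $\W_3(\rho_N,\tilde\rho)\le d$. Together with \eqref{cell} for $u$ and Morrey's inequality for $u_*$ in each $Q_i$, this gives $\cH_N\ls\tilde\cH+\gamma^{-1}(1+\|\nabla u\|_2^2)$. At $t=0$ the same holds with $\cH_N$ and $\tilde\cH$ exchanged. It thus suffices to estimate $\tilde\cH$.

By \eqref{cell}, $\frac1N\sum_i\fint_{Q_i}|\dot u-\dot V_i|^2\ls\gamma^{-1}\|\nabla\dot u\|_2^2$. Hence Proposition \ref{pro:steady}(iv) shows that, on divergence free test functions,
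\[
\kappa(\partial_tu+u\cdot\nabla u)+\mu\tilde\rho\dot u-\Delta u=\tilde\rho g+\mathfrak r,\qquad\|\mathfrak r\|_{\dot H^{-1}}\ls\gamma^{-1/2}(F+\mu\|\nabla\dot u\|_2)+\phi^{1/2}Z .
\]
We subtract \eqref{limit} and test with $\bar u$. Since $\dot u-a_*=\dot{\bar u}+(\bar u-w)\cdot\nabla u_*$, we obtain
\begin{multline*}
\frac12\ddt\int(\kappa+\mu\tilde\rho)|\bar u|^2+\|\nabla\bar u\|_2^2=-\int\Big(\big((\kappa+\mu\tilde\rho)\bar u-\mu\tilde\rho w\big)\cdot\nabla u_*\Big)\cdot\bar u\\
+\int(\tilde\rho-\rho_*)(g-\mu a_*)\cdot\bar u+(\mu_*-\mu)\int\rho_*a_*\cdot\bar u+\langle\mathfrak r,\bar u\rangle .
\end{multline*}
The first term on the right is $\ls(1+\|\nabla u_*\|_\infty^2)\tilde\cH+\|w\|_{L^2(\tilde\rho)}^2$. For the second, we apply \eqref{loeper} with $q=2$ to $g\cdot\bar u$ and with $q=3$ to $a_*\cdot\bar u$. As $\|\nabla(a_*\cdot\bar u)\|_{3/2}\ls\|\nabla a_*\|_2\|\nabla\bar u\|_2$, this term is $\ls(1+\|\nabla a_*\|_2)\eta\|\nabla\bar u\|_2$. The third is $\ls|\mu-\mu_*|\|\nabla a_*\|_2\|\nabla\bar u\|_2$. We add \eqref{eta}, multiplied by $\eta$, and conclude by the inequalities of Young and Gronwall.
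\end{proof}

\subsection{Uniform estimates on the accelerations and the minimal distance}

The statements of this subsection are proved in Sections \ref{sec:slip} and \ref{sec:acc}. The first concerns the initial time.

\begin{lem}\label{lem:initial}
At $t=0$ we have $\theta E+L\ls1$, and $\|w\|_\infty\to0$ as $N\to\infty$.
\end{lem}

Let $K\ge1$ and $T_N\le T$. The \emph{buckling assumptions} are that $u$ and $b$ exist on $[0,T_N]$ and satisfy there
\begin{gather}
\dmin\ge8d,\qquad\tau'L\le\tfrac15,\qquad\|w\|_\infty\le1,\label{B1}\\
\sup_{[0,T_N]}\big(\theta E+\|\nabla u\|_2^2\big)+\int_0^{T_N}\big(\theta\|\nabla\dot u\|_2^2+L^2\big)\le K.\label{B2}
\end{gather}
Constants in $\ls$ do \emph{not} depend on $K$, while $C_K$ may. We write $o(1)$ for quantities that tend to zero as $N\to\infty$ for fixed $K$, uniformly in $T_N$. Norms with subscript $t$ are taken over $(0,T_N)$. The next three propositions assume \eqref{B1}--\eqref{B2} and that $N$ is large, depending on $K$.

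\begin{prop}\label{pro:slip}
We have
\[
\|F\|_{L^\infty_t}+\|Z\|_{L^2_t}+\gamma^{1/2}\|w\|_{L_t^2L^6(\tilde\rho)}\le C_K,\qquad\|w\|_{L_t^\infty L^\infty}+\|u^s\|_{L_t^\infty L^\infty}=o(1).
\]
\end{prop}

Inserting this into Proposition \ref{pro:energy}, we obtain
\begin{equation}\label{close}
\sup_{[0,T_N]}\cH_N+\|\nabla(u-u_*)\|^2_{L^2_tL^2}\le C_K\big(\cH_N(0)+\gamma^{-1}+\phi+|\mu-\mu_*|^2\big)=o(1).
\end{equation}
This smallness leads to bounds that no longer involve $K$.

\begin{prop}\label{pro:lip}
We have $\sup_t\tau'L=o(1)$, and there is a universal constant $C_0$ such that
\[
\|L\|_{L_t^2}\le C_0\|\nabla u_*\|_{L^2(0,T;L^\infty)}+o(1).
\]
\end{prop}

\begin{prop}\label{pro:acc}
There is $C_1$, independent of $K$, such that
\[
\sup_{[0,T_N]}\big(\theta E+\|\nabla u\|_2^2\big)+\theta\int_0^{T_N}\|\nabla\dot u\|_2^2\le C_1 .
\]
\end{prop}

\subsection{Proof of Theorem \ref{main}}

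\step1{Setup of the buckling argument.}
We choose the constants in the following order. First,
\[
\Lambda=C_0\|\nabla u_*\|_{L^2(0,T;L^\infty)}+1,\qquad c_0=\frac{e^{-\Lambda\sqrt T}}{16M}.
\]
This is possible because $C_0$ does not depend on $c_0$. The choice of $c_0$ determines $C_1$, which by Lemma \ref{lem:initial} we may assume to exceed $\theta E(0)+M^2$. Finally, let $K=C_1+\Lambda^2+1$.

Let $T_N$ be the supremum of the times in $[0,T]$ up to which the buckling assumptions hold. For fixed $N$, all quantities involved are continuous in time by Proposition \ref{pro:fixedN}. Thus $T_N>0$ for large $N$, by Lemma \ref{lem:initial}. By \eqref{F}, the buckling assumptions and Proposition \ref{pro:fixedN}, both $u$ and $b$ extend beyond $T_N$.

\step2{Conclusion of the buckling argument.}
For large $N$, Proposition \ref{pro:lip} gives $\|L\|_{L^2_t}\le\Lambda$. Since $\dot X_i=b(X_i)$,
\[
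\dmin(t)\ge\dmin(0)e^{-\Lambda\sqrt T}\ge16d\qquad\text{for }t\le T_N .
\]
By Propositions \ref{pro:slip}--\ref{pro:acc}, the other inequalities in \eqref{B1}--\eqref{B2} are strict as well. Hence $T_N=T$. This proves the existence on $[0,T]$ and \eqref{dmin}, and \eqref{close} becomes \eqref{rate}.

\step3{Uniform convergence.}
We apply the inequality
\begin{equation}\label{GN}
\|\varphi\|_\infty\ls\|\nabla\varphi\|_2^{1/2}\|\nabla\varphi\|_6^{1/2},\qquad\varphi\in\dot H^1,
\end{equation}
to $u^r-u_*$. By Proposition \ref{pro:steady}(i) and \eqref{rate}, its gradient is bounded in $L_t^\infty L^6$ and tends to zero in $L_t^2L^2$. Since $u^s\to0$ uniformly, $u\to u_*$ in $L^2_tL^\infty$. \qed

\section{Control of the slip velocities and the minimal distance}\label{sec:slip}

We begin with two elementary facts about the ingredients of \eqref{carrier}.

\begin{lem}\label{lem:tools}
\begin{enumerate}[(i)]
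\item With a universal constant, $\|\nabla\cP\varphi\|_q\le C\|\nabla\varphi\|_q$ for $q\in\{6,\infty\}$, and $\|\cP\varphi-\varphi\|_\infty\le Cd^{1/2}\|\nabla\varphi\|_6$. Moreover,
\begin{equation}\label{PU}
\|\nabla\cP U\|_2\ls\|\nabla u\|_2,\qquad\|\nabla(\cP U)^{\displaystyle\cdot}\|_2\ls\|\nabla\dot u\|_2+L\|\nabla u\|_2 .
\end{equation}
\item Let $q\in[2,\infty]$, $\tau>0$, $\tau L\le\frac15$ and $\tau\dot y+y=k$. Then $Y=\|\nabla y\|_q$ and $Y_0=\|\nabla k\|_q$ satisfy, on every interval $(0,t)$,
\begin{equation}\label{relax}
\begin{aligned}
\|Y\|_{L^2}&\le\tau^{1/2}Y(0)+2\|Y_0\|_{L^2},\\
\|Y\|_{L^\infty}&\le Y(0)+\min\{2\|Y_0\|_{L^\infty},\,\tau^{-1/2}\|Y_0\|_{L^2}\}.
\end{aligned}
\end{equation}
If $\tau\dot y_i+y_i=k_i$ for all $i$, then \eqref{relax} holds for $Y=|y|_q$ and $Y_0=|k|_q$, without any condition on $L$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The first claims follow from Morrey's inequality in the balls $B_{2d}(X_i)$. Next, $|\nabla U(x)|\ls\fint_{B_d(x)}|\nabla u|$. Differentiating the identity
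\[
\dot U(x)=(\omega*\dot u)(x)+\int\omega(x-x')\big((b(x)-b(x'))\cdot\nabla\big)u(x')\dd x'
\]
gives $|\nabla\dot U(x)|\ls\fint_{B_d(x)}(|\nabla\dot u|+L|\nabla u|)$. Furthermore,
\[
(\cP U)^{\displaystyle\cdot}=\cP\dot U+\sum_i\dot\chi_i(U(X_i)-U),\qquad\dot\chi_i=(b-V_i)\cdot\nabla\chi_i,\qquad|\dot\chi_i|+d|\nabla\dot\chi_i|\ls L .
\]
Since $|\nabla\cP\varphi(x)|\ls\sup_{B_{2d}(x)}|\nabla\varphi|$, we obtain \eqref{PU}.

(ii) We use Duhamel's formula along the flow of $b$. Composition with the flow between the times $s$ and $t$ increases the $L^q$ norm of a gradient at most by the factor $\exp((1+3/q)\int_s^tL)\le e^{(t-s)/(2\tau)}$. Hence
\[
Y(t)\le e^{-t/(2\tau)}Y(0)+\frac1\tau\int_0^te^{-(t-s)/(2\tau)}Y_0(s)\dd s,
\]
and \eqref{relax} follows from Young's convolution inequality. The discrete case is the same.
\end{proof}

Let $\beta=v-\cP U-g_\gamma$ be the slip of the fictitious particles. It vanishes if $\tau'=0$, and otherwise belongs to $\dot H^1$ by Duhamel's formula. Since $b=V_i$ in $Q_i$, the time derivative of $U(X_i)$ is $\dot U_i:=(\omega*\dot u)(X_i)$. We have $\zeta_i=z_i-\beta(X_i)$, and \eqref{drag} and \eqref{carrier} give
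\begin{equation}\label{odes}
\tau\dot z_i+z_i=r_i-\tau\dot U_i,\qquad\tau'\dot\beta+\beta=-\tau'(\cP U)^{\displaystyle\cdot},\qquad\tau\dot\zeta_i+\zeta_i=r_i-(\tau-\tau')\dot U_i .
\end{equation}
For $\tau=0$ these relations are algebraic, and the bounds that we derive from \eqref{relax} are immediate. Note that $\tau-\tau'\le d^{5/3}$, and that $\tau-\tau'=0$ if $\kappa=0$. By H\"older's inequality,
\begin{equation}\label{Udot}
|(\dot U_i)|_2\ls\|\dot u\|_2,\qquad|(\dot U_i)|_6+d^{1/2}|(\dot U_i)|_\infty\ls\|\nabla\dot u\|_2 .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:initial}]
We apply Section \ref{sec:steady} to the data in \ref{H3}. For these data $F+Z\ls1$, and $\|u^s\|_\infty\ls1/\gamma$ by \eqref{near}. Thus $\|\nabla U\|_\infty\ls1$ and $\|u-\cP U\|_\infty\to0$. By \eqref{stokeslaw},
\[
z_i(0)=\frac{h(X_i)}{6\pi\gamma}+(\Psi*f^0)(X_i).
\]
If $\tau'>0$, then $\zeta_i(0)$ is the last term. If $\tau'=0$, then $\zeta(0)=z(0)$ and $|h|/\gamma\ls\tau$. With \eqref{r}, Proposition \ref{pro:steady}(i) and Lemma \ref{lem:tools}(i), we find at $t=0$
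\begin{equation}\label{initial}
\begin{gathered}
\gamma|z|_6\ls1,\qquad|\zeta|_2\ls d^2+\tau-\tau',\qquad|\zeta|_\infty\ls d^{3/2},\qquad|\Omega|_\infty\ls R^{-1/2},\\
\|\nabla v\|_{L^2\cap L^\infty}\ls1,\qquad\|\beta\|_\infty+\|\nabla\beta\|_2\ls\tau/\theta .
\end{gathered}
\end{equation}
Hence $\|\nabla b\|_{L^2\cap L^\infty}\ls1$ and $\|w\|_\infty\to0$.

To bound $E(0)$, we compare \eqref{steady} for the data \eqref{data} and for those in \ref{H3}. If $\kappa=0$, this gives $\mu\dot V_i=-h(X_i)$ and $\dot\Omega_i=0$, so that $\theta E\ls1$. If $\kappa>0$, it gives by density
\[
\int m\dot u\cdot\varphi=-\int(f^0+\kappa w\cdot\nabla u)\cdot\varphi-\frac1N\sum_ih(X_i)\cdot\varphi(X_i)\ls\Big(\int m|\varphi|^2\Big)^{1/2}
\]
for all rigid divergence free $\varphi\in L^2$. The field $u\cdot\nabla b-u\dv b$ vanishes in the particles and has the same divergence as $\dot u$. Its $L^2$ norm is $\ls\|u\|_6\|\nabla b\|_3\ls1$. Taking for $\varphi$ the difference of $\dot u$ and this field, we obtain $E\ls1$.
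\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:slip}]
By \eqref{F}, $F\le C_K$. If $\kappa>0$, we also have $\|\dot u\|_2\le C_K$.

\step1{Uniform smallness of $w$.}
From \eqref{odes}, \eqref{r}, \eqref{Udot} and \eqref{initial} we get
\begin{equation}\label{zeta2}
|\zeta|_2\le C_K(d^2+\tau-\tau')\le C_Kd^{5/3}.
\end{equation}
By \eqref{inverse}, $|\zeta|_\infty\le C_Kd^{1/6}$. If $\tau'>0$, Lemma \ref{lem:tools} gives
\[
\|\nabla\beta\|_2\ls\frac\tau\theta+\tau^{1/2}\|\nabla(\cP U)^{\displaystyle\cdot}\|_{L_t^2L^2}\le C_K\gamma^{-1/2},\qquad\|\nabla v\|_6+\|\nabla\cP U\|_6\le C_K .
\]
Thus $\|\beta\|_\infty=o(1)$ by \eqref{GN}. Together with Proposition \ref{pro:steady}(i), this yields
\[
\|u^r-b\|_\infty\le\|u^r-\cP U\|_\infty+|g_\gamma|+\|\beta\|_\infty+|\zeta|_\infty=o(1).
\]
By the same proposition and \eqref{data}, $|\frac3{10}\tau\dot\Omega_i+\Omega_i|\le C_KR^{-1/2}$. With \eqref{initial} we get $R|\Omega|_\infty\le C_KR^{1/2}$. In $B_i$ we therefore have $u^s=\Omega_i\times(x-X_i)+b-u^r=o(1)$. Proposition \ref{pro:steady}(ii) now shows that $\|u^s\|_\infty+\|I\nabla u^s\|_\infty=o(1)$, and hence $\|w\|_\infty=o(1)$. Since $\|I\nabla u^r\|_\infty\le C_K$ by \eqref{riesz}, we also obtain
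\begin{equation}\label{conv}
\|I(w\cdot\nabla u)\|_\infty=o(1).
\end{equation}
All these bounds are uniform in time.

\step2{Estimate of the forces.}
We use \eqref{r} with $f_1=\kappa(|\dot u|+|\nabla u^r|)$ and $f_2=\kappa|\nabla u^s|$. By \eqref{scales},
\[
\gamma|r|_6\ls\gamma d^2(\kappa\|\nabla\dot u\|_2+F)+\gamma^{1/2}dF\ls\kappa\|\nabla\dot u\|_2+F .
\]
Moreover, $\gamma\tau|(\dot U_i)|_6\ls\mu\|\nabla\dot u\|_2$. Both right-hand sides are bounded in $L^2_t$ by \eqref{B2}. Hence \eqref{odes}, \eqref{relax}, \eqref{initial} and \eqref{drag} give
\begin{equation}\label{z6}
\big\|\gamma|z|_6+|G|_6\big\|_{L_t^2}\le C_K .
\end{equation}
By \eqref{cell}, $R|\dot\Omega|_2\ls\gamma^{-1/2}\|\nabla\dot u\|_2$, so that
\begin{equation}\label{torque}
Rd^{-3/2}|H|_2\ls R^{1/2}\mu\|\nabla\dot u\|_2=o(1)\quad\text{in }L^2_t .
\end{equation}
Finally, $\|If\|_\infty\ls\kappa(\|\dot u\|_2+\|\nabla\dot u\|_2)+o(1)$ by \eqref{riesz} and \eqref{conv}. This proves $\|Z\|_{L^2_t}\le C_K$.

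\step3{Estimate of $w$ near the particles.}
In $Q_i$ we have $w=u-U(X_i)-z_i-g_\gamma$. We split $u=u^r+u^s$, and apply Poincar\'e's inequality to $u^r$ and Sobolev's inequality to $u^s$. This gives
\[
\|w\|_{L^6(\tilde\rho)}\ls d\|\nabla u^r\|_6+\|\nabla u^s\|_2+|z|_6+\gamma^{-1},
\]
which is at most $C_K\gamma^{-1/2}$ in $L^2_t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:lip}]
Split $f$ into $f_1=-\kappa\dot u$ and $f_2=-\kappa w\cdot\nabla u$. For $\ell>0$, the mean of $\nabla U=\omega*\nabla u$ over any ball of radius $\ell$ is bounded by
\[
C\big(\|\nabla u_*\|_\infty+\ell^{-3/2}\|\nabla(u-u_*)\|_2\big),
\]
with $C$ universal. Its oscillation on that ball is controlled by Proposition \ref{pro:steady}(iii). By \eqref{conv}--\eqref{torque} and \eqref{close},
\[
\|\nabla U\|_{L_t^2L^\infty}\le C\|\nabla u_*\|_{L^2(0,T;L^\infty)}+C_K\ell^{1/2}+(1+\ell^{-3/2})\,o(1).
\]
Letting $\ell$ tend to zero slowly with $N$, we make the last two terms $o(1)$. By Lemma \ref{lem:tools} and \eqref{initial}, $\nabla v$ satisfies the same bound with a larger universal constant $C_0$.

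By \eqref{r}, \eqref{Udot} and \eqref{conv}, the source term of $\zeta$ in \eqref{odes} satisfies
\[
d^{-1}\max_i|r_i-(\tau-\tau')\dot U_i|\ls\kappa d^{1/6}\|\nabla\dot u\|_2+\|If_2\|_\infty=o(1)\quad\text{in }L^2_t .
\]
Hence $d^{-1}|\zeta|_\infty=o(1)$ in $L_t^2$. Since $L\le\|\nabla v\|_\infty+Cd^{-1}|\zeta|_\infty$, the bound on $\|L\|_{L^2_t}$ follows. If $\tau'>0$, the second line of \eqref{relax}, applied to $v$ and $\zeta$, gives $L\le C_K\tau^{-1/2}$. So $\tau'L=o(1)$.
\end{proof}

\section{Estimates for the accelerations}\label{sec:acc}

In this section we assume \eqref{B1}--\eqref{B2} and prove Proposition \ref{pro:acc}. Differentiation along $b$ produces terms that contain $\dot b$. We split this field into a part controlled in $\dot H^1$ and an oscillating part, to which Proposition \ref{pro:steady}(v) applies.

\begin{lem}\label{lem:bdot}
We have $\|\nabla b(t)\|_2\ls1+\sup_{[0,t]}\|\nabla u\|_2$. Moreover, $\dot b=a+\xi$ with $\xi=\sum_i\chi_i\dot\zeta_i$ and $a\in\dot H^1$, where
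\begin{equation}\label{a}
\theta\int_0^t\|\nabla a\|_2^2\ls\theta\int_0^t\big(\|\nabla\dot u\|_2^2+L^2\|\nabla u\|_2^2\big)+o(1)\qquad\text{for all }t\le T_N .
\end{equation}
If $\kappa=0$, then $\xi=0$. If $\kappa>0$, then $\nu|\dot\zeta|_2=o(1)$ in $L^2_t$.
\end{lem}

\begin{proof}
The first bound follows from Lemma \ref{lem:tools}, \eqref{initial} and \eqref{zeta2}. We have $a=\dot v+\sum_i\dot\chi_i\zeta_i$. The gradient of the sum is $\ls Ld^{-1}|\zeta|_2\le C_Kd^{2/3}L$ in $L^2$. If $\tau'=0$, then $\dot v=(\cP U)^{\displaystyle\cdot}$. Otherwise $\dot v=-\beta/\tau$, and \eqref{relax} and \eqref{initial} give
\[
\theta^{1/2}\|\nabla\dot v\|_{L^2(0,t;L^2)}\ls(\tau/\theta)^{1/2}+\theta^{1/2}\|\nabla(\cP U)^{\displaystyle\cdot}\|_{L^2(0,t;L^2)} .
\]
In both cases \eqref{a} follows from \eqref{PU}.

If $\kappa=0$, then $r=0$ and $\zeta(0)=0$, so $\zeta=0$. Let $\kappa>0$, and recall that $\nu=1+d^{-1}\phi^{5/6}\log N$. If $\tau'=0$, then $\dot\zeta_i=\dot V_i-\dot U_i$, and \eqref{cell} gives $|\dot\zeta|_2\ls\gamma^{-1/2}\|\nabla\dot u\|_2$. By \eqref{scales} and \ref{H1},
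\[
\nu\gamma^{-1/2}\ls\gamma^{-1/2}+\phi^{2/3}\log N\to0 .
\]
If $\tau'>0$, then $\tau>d^{5/3}$. By \eqref{odes}, \eqref{r} and \eqref{zeta2}, $|\dot\zeta|_2\le C_Kd^2/\tau\le C_Kd^{1/3}$. In this case also $\gamma\ls d^{-5/3}$, so that $\phi\sim(\gamma d^2)^3\ls d$. Hence $\nu d^{1/3}\ls d^{1/6}\log N\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:acc}]
By \eqref{steady} and \eqref{data}, for all rigid test functions,
\begin{equation}\label{weak}
\int\Big(m\dot u\cdot\varphi+\kappa(w\cdot\nabla u)\cdot\varphi+\nabla u:\nabla\varphi-p\dv\varphi\Big)=\frac1N\sum_ig\cdot\varphi(X_i).
\end{equation}
We will use $\dot m=0$ and the identities
\begin{equation}\label{rules}
\ddt\int\varphi=\int(\dot\varphi+\varphi\dv b),\qquad(\nabla\varphi)^{\displaystyle\cdot}=\nabla\dot\varphi-\nabla\varphi\nabla b,\qquad\dv\dot u=D:=\tr(\nabla u\nabla b).
\end{equation}
For $t>0$, Proposition \ref{pro:fixedN} provides the regularity needed below. In particular, $m^{1/2}\ddot u\in L^2$ and $\dot p\in L^2+L^6$. The field $\dot u$ may be used as a test function after a cut-off at infinity. The resulting pressure terms vanish in the limit, because $\dot u\in L^2\cap L^6$ if $\kappa>0$, and $p,\dot p\in L^2$ if $\kappa=0$.

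\step1{Estimate of $\nabla u$.}
Let $J=\frac12\|\nabla u\|_2^2-\frac1N\sum_ig\cdot V_i$. By \eqref{cell} and Sobolev's inequality, $|V|_2\ls\|\nabla u\|_2$. Taking $\varphi=\dot u$ in \eqref{weak} gives
\[
\ddt J+E\ls E^{1/2}\|\nabla u\|_2+L\|\nabla u\|_2^2+\|p\|_{L^6(\cO)}\|\nabla u\|_2\|\nabla b\|_3 .
\]
As $\|\nabla b\|_3\le L^{1/3}\|\nabla b\|_2^{2/3}$, we get $\ddt J\le C_K(1+L)$.

By \eqref{close}, $\|\nabla(u-u_*)\|_{L_t^2L^2}\le\delta$ for some $0<\delta=o(1)$. For each $t\le T_N$ there is thus $s\in[t-\delta,t]$, $s\ge0$, such that $s=0$ or $\|\nabla(u-u_*)(s)\|_2^2\le\delta$. Then $J(s)\ls1$ and $J(t)\le J(s)+C_K\delta^{1/2}$. We conclude that $\|\nabla u\|_2\ls1$ for large $N$.

Set $\Gamma=\|\nabla u\|_{L^3(\cO)}$. By interpolation and Proposition \ref{pro:steady}(i), we have $\Gamma\ls F^{1/2}$, and also $\Gamma\le\|\nabla u_*\|_3+C_K\|\nabla(u-u_*)\|_2^{1/2}$. With \eqref{F}, \eqref{close}, Lemma \ref{lem:bdot} and Proposition \ref{pro:lip}, we arrive at the following bounds, which are independent of $K$:
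\begin{equation}\label{low}
\|\nabla u\|_2+\|\nabla b\|_2\ls1,\quad\|\nabla b\|_3\ls L^{1/3},\quad F^2\ls1+\theta E,\quad\int_0^{T_N}(L^2+\Gamma^2)\ls1 .
\end{equation}

\step2{The differentiated equation.}
Fix a time and a rigid test function, and extend the latter by $\dot\varphi=0$. It remains rigid, and $\varphi(X_i)$ is constant in time. Differentiating \eqref{weak} with the help of \eqref{rules}, we find
\begin{multline*}
\Big|\int\Big(m\ddot u\cdot\varphi+\kappa\big((\dot u-\dot b)\cdot\nabla u+w\cdot\nabla\dot u\big)\cdot\varphi+\nabla\dot u:\nabla\varphi-\dot p\dv\varphi\Big)\Big|\\
\ls\int|\nabla b|\Big(\big(m|\dot u|+\kappa|\nabla u|\big)|\varphi|+\big(|\nabla u|+|p|\big)|\nabla\varphi|\Big).
\end{multline*}
We take $\varphi=\dot u$. The first term equals $\frac12\ddt E+O(LE)$. The pressure term is
\[
\int\dot pD=\ddt\int pD-\int p\tr(\nabla u\nabla\dot b)+O\Big(\int|p||\nabla b|\big(|\nabla\dot u|+|\nabla u||\nabla b|\big)\Big).
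\]
We insert $\dot b=a+\xi$. The fields $\nabla b$, $\nabla a$ and $\nabla\xi$ are supported in $\cO$, where $p$ and $\nabla u$ are $\ls F$ in $L^6$. H\"older's inequality, \eqref{low} and Proposition \ref{pro:steady}(v) yield
\begin{multline}\label{hoff}
\ddt\Big(\frac E2-\int pD\Big)+\|\nabla\dot u\|_2^2\ls LE+\big(\|\nabla\dot u\|_2+L\big)E^{1/2}+\kappa\big(\|\nabla\dot u\|_2+\|\nabla a\|_2\big)\|\dot u\|_3\\
+F\big(L^{1/3}\|\nabla\dot u\|_2+L^{4/3}+\Gamma\|\nabla a\|_2\big)+\Xi .
\end{multline}
Here $\Xi=|\dot\zeta|_2F(\|\nabla\dot u\|_2+\nu Z)$ collects the two terms containing $\xi$. By Lemma \ref{lem:bdot}, Proposition \ref{pro:slip} and \eqref{B2}, $\int_0^{T_N}\Xi=o(1)$.

\step3{Conclusion.}
We have $\kappa\|\dot u\|_3\ls E^{1/4}\|\nabla\dot u\|_2^{1/2}$. For every $\varepsilon>0$, Young's inequality therefore bounds the right-hand side of \eqref{hoff} by
\[
\varepsilon\big(\|\nabla\dot u\|_2^2+\|\nabla a\|_2^2\big)+C_\varepsilon(1+L^2+\Gamma^2)(1+E+F^2)+\Xi .
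\]
The correction to $E$ is of lower order:
\[
\Big|\int pD\Big|\ls F\,\Gamma\,\|\nabla b\|_2\ls F^{3/2}\ls1+(\theta E)^{3/4}.
\]
We multiply \eqref{hoff} by $\theta\ls1$ and integrate in time. For small $\varepsilon$, the terms with $\nabla\dot u$ and $\nabla a$ are absorbed by means of \eqref{a} and \eqref{low}. Since $\theta E(0)\ls1$ by Lemma \ref{lem:initial}, we obtain for large $N$
\[
\theta E(t)+\theta\int_0^t\|\nabla\dot u\|_2^2\ls1+\int_0^t(1+L^2+\Gamma^2)(1+\theta E).
\]
Gronwall's inequality and \eqref{low} finish the proof.
\end{proof}

\appendix

\section{Strong solutions for a fixed number of particles}\label{sec:fixedN}

We record the local theory in the form used above. It is classical in substance, see \cite{Tak03}, and no uniformity in $N$ is claimed.

Fix a configuration $\bar X$ without contact, with fluid domain $\mathcal F$. For $X$ near $\bar X$, let $\Lambda_X$ be the time-one flow of $\frac12\sum_i\curl(\bar\chi_i\,(X_i-\bar X_i)\times x)$. Here the $\bar\chi_i$ are smooth cut-offs with disjoint compact supports, equal to $1$ near $\overline{B_R(\bar X_i)}$. The map $\Lambda_X$ preserves volume, depends smoothly on $X$, and is a translation near each ball. We define $\hat u$ and $\hat p$ by
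\[
u\circ\Lambda_X=\nabla\Lambda_X\,\hat u,\qquad\hat p=p\circ\Lambda_X .
\]
This transformation preserves rigidity and the divergence condition.

\begin{prop}\label{pro:fixedN}
Let the balls be initially disjoint and let $u(0)$ be as in \ref{H3}. Then \eqref{fluid}--\eqref{newton} has a unique maximal solution, on an interval $[0,T_{\max})$, with the following regularity in the above local coordinates.
\begin{enumerate}[(i)]
\item If $\kappa=0$, then $\hat u\in\dot H^1$ and $\nabla\hat u,\hat p\in H^1(\mathcal F)$ depend smoothly on $t\ge0$.
\item If $\kappa>0$, then $\hat u\in H^1(\R^3)\cap H^2(\mathcal F)$, $\partial_t\hat u\in L^2$ and $\hat p\in\dot H^1(\mathcal F)$ are continuous for $t\ge0$ and smooth for $t>0$. Moreover, $\partial_t\hat u\in L^2_tH^1$ near $t=0$.
\end{enumerate}
If $T_{\max}<\infty$, then $(\dmin-2R)^{-1}+\|\nabla u\|_2+\kappa\|\partial_tu+u\cdot\nabla u\|_2$ is unbounded on $[0,T_{\max})$.
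\end{prop}

\begin{proof}
If $\kappa=0$, then $(\hat u,\hat p)$ solves an elliptic problem in $\mathcal F$ that depends smoothly on $(X,V,\Omega)$. Thus \eqref{newton} is a smooth system of ordinary differential equations.

Let $\kappa>0$. Let $\mathbb H$ be the space of rigid divergence free fields in $L^2(m\dd x)$, and set $\mathbb V=\mathbb H\cap H^1(\R^3)$ and $\mathbb D=\mathbb V\cap H^2(\mathcal F)$. Transforming the solution and the test functions, we obtain
\[
\dot X_i=\hat u(\bar X_i),\qquad\mathsf M(X)\partial_t\hat u+\mathsf A(X)\hat u+\mathsf B(X)(\hat u,\hat u)=\mathsf g .
\]
Here $\mathsf g\in\mathbb H$, the operator $\mathsf M(X)$ is positive definite on $\mathbb H$, and $\mathsf A(X)$ maps $\mathbb D$ to $\mathbb H$ and $\mathbb V$ to $\mathbb V'$. The bilinear map $\mathsf B(X)$ is of convection type, and is bounded from the trace space $(\mathbb H,\mathbb D)_{3/4,4}$ to $\mathbb H$. All three depend smoothly on $X$.

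We have $\mathsf M(\bar X)=\Id$, and $\mathsf A(\bar X)$ is the nonnegative self-adjoint operator associated with the Dirichlet form on $\mathbb V$. Its domain is $\mathbb D$ by regularity for the Stokes equations. In particular, it has maximal $L^4$ regularity on bounded time intervals. For quasilinear equations with smooth coefficients and this property, \cite[Theorems 5.1.1 and 5.2.1]{PS16} provide a unique local solution in $W^{1,4}_t\mathbb H\cap L^4_t\mathbb D$. Its existence time is locally uniform for data in the trace space, and it is smooth in $t>0$ with values in $\mathbb D$.

Since $\hat u(0)\in\mathbb D$, the energy estimate for $\hat u-\hat u(0)$ gives $\|\hat u(t)-\hat u(0)\|_2\le Ct$. The energy estimate for difference quotients in time then gives $\partial_t\hat u\in L_t^\infty\mathbb H\cap L_t^2\mathbb V$. By the differentiated equation, $\partial_t\hat u$ is continuous in $\mathbb H$ up to $t=0$. The claims on $\hat u$ and $\hat p$ follow by elliptic regularity.

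Finally, suppose that the quantity in the statement stays bounded up to a finite time. Then $X$ converges to a configuration without contact. In the coordinates based at that configuration, $\hat u$ is bounded in $\mathbb D$ and Lipschitz in $\mathbb H$. Hence it converges in the trace space, and the solution can be continued.
\end{proof}

\begin{thebibliography}{BFRZ26}

\bibitem[All90]{All90} G. Allaire. Homogenization of the Navier-Stokes equations in open sets perforated with tiny holes I, II. \emph{Arch. Rational Mech. Anal.} 113 (1990).

\bibitem[BFRZ24]{BFRZ24} M. Bravin, E. Feireisl, A. Roy and A. Zarnescu. On the collective effect of a large system of heavy particles immersed in a Newtonian fluid. arXiv:2407.08595.

\bibitem[BFRZ26]{BFRZ26} M. Bravin, E. Feireisl, A. Roy and A. Zarnescu. On the impact of clusters of rigid balls on the motion of a viscous fluid. arXiv:2607.16470.

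\bibitem[CK03]{CK03} H. J. Choe and H. Kim. Strong solutions of the Navier-Stokes equations for nonhomogeneous incompressible fluids. \emph{Comm. Partial Differential Equations} 28 (2003).

\bibitem[DM19]{DM19} R. Danchin and P. B. Mucha. The incompressible Navier-Stokes equations in vacuum. \emph{Comm. Pure Appl. Math.} 72 (2019).

\bibitem[DGR08]{DGR08} L. Desvillettes, F. Golse and V. Ricci. The mean-field limit for solid particles in a Navier-Stokes flow. \emph{J. Stat. Phys.} 131 (2008).

\bibitem[Ert22]{Ert22} L. Ertzbischoff. Global derivation of a Boussinesq-Navier-Stokes type system from fluid-kinetic equations. arXiv:2202.08181.

\bibitem[FRZ22]{FRZ22} E. Feireisl, A. Roy and A. Zarnescu. On the motion of a large number of small rigid bodies in a viscous incompressible fluid. arXiv:2209.09284.

\bibitem[Gal11]{Gal11} G. P. Galdi. \emph{An introduction to the mathematical theory of the Navier-Stokes equations. Steady-state problems}. 2nd ed. Springer, 2011.

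\bibitem[GJV04]{GJV04} T. Goudon, P.-E. Jabin and A. Vasseur. Hydrodynamic limit for the Vlasov-Navier-Stokes equations II. Fine particles regime. \emph{Indiana Univ. Math. J.} 53 (2004).

\bibitem[HM24]{HM24} D. Han-Kwan and D. Michel. On hydrodynamic limits of the Vlasov-Navier-Stokes system. \emph{Mem. Amer. Math. Soc.} 302 (2024).

\bibitem[Hau09]{Hau09} M. Hauray. Wasserstein distances for vortices approximation of Euler-type equations. \emph{Math. Models Methods Appl. Sci.} 19 (2009).

\bibitem[H\"of18a]{Hof18a} R. M. H\"ofer. Sedimentation of inertialess particles in Stokes flows. \emph{Comm. Math. Phys.} 360 (2018).

\bibitem[H\"of18b]{Hof18b} R. M. H\"ofer. The inertialess limit of particle sedimentation modeled by the Vlasov-Stokes equations. \emph{SIAM J. Math. Anal.} 50 (2018).

\bibitem[H\"of21]{Hof21} R. M. H\"ofer. Convergence of the method of reflections for particle suspensions in Stokes flows. \emph{J. Differential Equations} 297 (2021).

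\bibitem[HMS25]{HMS25} R. M. H\"ofer, A. Mecherbet and R. Schubert. Derivation of the monokinetic Vlasov-Stokes equations. arXiv:2511.14612.

\bibitem[HS21]{HS21} R. M. H\"ofer and R. Schubert. The influence of Einstein's effective viscosity on sedimentation at very small particle volume fraction. \emph{Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire} 38 (2021).

\bibitem[HS23a]{HS23a} R. M. H\"ofer and R. Schubert. Sedimentation of particles with very small inertia I: Convergence to the transport-Stokes equation. arXiv:2302.04637.

\bibitem[HS23b]{HS23b} R. M. H\"ofer and R. Schubert. Sedimentation of particles with very small inertia II: Derivation, Cauchy problem and hydrodynamic limit of the Vlasov-Stokes equation. arXiv:2311.01891.

\bibitem[Hoff95]{Hoff95} D. Hoff. Global solutions of the Navier-Stokes equations for multidimensional compressible flow with discontinuous initial data. \emph{J. Differential Equations} 120 (1995).

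\bibitem[JO04]{JO04} P.-E. Jabin and F. Otto. Identification of the dilute regime in particle sedimentation. \emph{Comm. Math. Phys.} 250 (2004).

\bibitem[LS78]{LS78} O. A. Ladyzhenskaya and V. A. Solonnikov. Unique solvability of an initial- and boundary-value problem for viscous incompressible nonhomogeneous fluids. \emph{J. Soviet Math.} 9 (1978).

\bibitem[Loe06]{Loe06} G. Loeper. Uniqueness of the solution to the Vlasov-Poisson system with bounded density. \emph{J. Math. Pures Appl.} 86 (2006).

\bibitem[LSZ18]{LSZ18} B. L\"u, X. Shi and X. Zhong. Global existence and large time asymptotic behavior of strong solutions to the Cauchy problem of 2D density-dependent Navier-Stokes equations with vacuum. \emph{Nonlinearity} 31 (2018).

\bibitem[Mec19]{Mec19} A. Mecherbet. Sedimentation of particles in Stokes flow. \emph{Kinet. Relat. Models} 12 (2019).

\bibitem[PS16]{PS16} J. Pr\"uss and G. Simonett. \emph{Moving interfaces and quasilinear parabolic evolution equations}. Birkh\"auser, 2016.

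\bibitem[Tak03]{Tak03} T. Takahashi. Analysis of strong solutions for the equations modeling the motion of a rigid-fluid system in a bounded domain. \emph{Adv. Differential Equations} 8 (2003).

\end{thebibliography}

\end{document}
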